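\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathcal H}
\newcommand{\WP}{\mathcal H\odot\mathcal H}
\newcommand{\Bd}{\mathbb B_d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Mult}{\operatorname{Mult}}
\newcommand{\Han}{\operatorname{Han}}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ls}{\lesssim}
\newcommand{\mm}{\mathfrak m}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Optimal Smirnov representations and duality]{Optimal Smirnov representations and duality for weak products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\HH$ be a space with a normalized complete Pick kernel. Aleman, Hartz, McCarthy and Richter wrote each function in the weak product $\WP$ as $\varphi/(1-\psi)^2$, with multipliers $\varphi,\psi$ and $\psi$ contractive. We lower the exponent to $1$, and to $1/2$ for functions in $\HH$. Both exponents are optimal whenever the kernel is unbounded. We also show that $\WP$ consists exactly of the quotients $\varphi/(1-\psi)^2$ with $1/(1-\psi)\in\HH$.

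For the standard Hilbert Besov spaces on the unit ball of $\mathbb C^d$ we identify the dual of the weak product by a Carleson measure condition. This extends the theorem of Arcozzi, Rochberg, Sawyer and Wick from the Dirichlet space of the disc to the whole scale, which includes the Drury--Arveson space. It follows that $h$ lies in the weak product of the Drury--Arveson or Dirichlet space of the ball if and only if $Rh=fRg$ for two functions $f,g$ in that space.
\end{abstract}

\maketitle

\section{Introduction}

Let $\HH$ be a separable Hilbert function space on a set $X$, with reproducing kernel $k$ and multiplier algebra $\Mult(\HH)$. We call $k$ a complete Pick kernel normalized at $z_0\in X$ if
\[
k_w(z)=\frac1{1-\la u(z),u(w)\ra},
\]
where $u$ maps $X$ into the open unit ball of a Hilbert space and $u(z_0)=0$. The Hardy, Dirichlet and Drury--Arveson spaces are examples, see \cite{AM}. We write $\mathcal S_0$ for the set of contractive multipliers $\psi$ with $\psi(z_0)=0$. For such $\psi$ the function $1-\psi$ is cyclic and has no zeros \cite{Smirnov}. In this paper a \emph{Herglotz function} is a function $c\,\frac{1+\psi}{1-\psi}$ with $c>0$ and $\psi\in\mathcal S_0$.

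The weak product $\WP$ is the Banach space of all sums $h=\sum f_jg_j$ with $\sum\|f_j\|\|g_j\|<\infty$, normed by the infimum of the latter sums. For the Hardy space it equals $H^1$.

By \cite{Smirnov,Factors}, each $f\in\HH$ has the form $\varphi/(1-\psi)$ with $\varphi\in\Mult(\HH)$ and $\psi\in\mathcal S_0$. Aleman, Hartz, McCarthy and Richter \cite{WP} then showed that each $h\in\WP$ has the form $\varphi/(1-\psi)^2$, so that $\WP$ lies in the Smirnov class of $\HH$. To obtain $\varphi\in\Mult(\HH)$ they assumed the column-row property, which Hartz \cite{Hartz} later proved for all complete Pick spaces. Together with work of Jury and Martin \cite{JM}, his theorem also gives $h=fg$ with $\|f\|\|g\|=\|h\|_{\WP}$. This was refined in \cite[Theorem 1.11]{Outer} to
\begin{equation}\label{square}
h=\varphi f^2,\qquad \|\varphi\|_{\Mult(\HH)}\le1,\qquad \|f\|^2=\|h\|_{\WP}.
\end{equation}

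Our first result cuts both exponents in half.

\begin{theorem}\label{A}
Let $\HH$ have a normalized complete Pick kernel.

\textup{(a)} If $\|f\|_\HH\le1$, then $f=\varphi\bigl(\frac{1+\psi}{1-\psi}\bigr)^{1/2}$ for a contractive multiplier $\varphi$ and some $\psi\in\mathcal S_0$.

\textup{(b)} If $\|h\|_{\WP}\le1$, then $h=\varphi\,\frac{1+\psi}{1-\psi}$ for a contractive multiplier $\varphi$ and some $\psi\in\mathcal S_0$.

\textup{(c)} Suppose that $\sup_zk_z(z)=\infty$ and $0<t<1$. Then some $f\in\HH$ is not of the form $\varphi/(1-\psi)^{t/2}$, and some $h\in\WP$ is not of the form $\varphi/(1-\psi)^t$, with $\varphi$ bounded and $\psi\in\mathcal S_0$.
\end{theorem}

Since $1+\psi$ and $(1+\psi)^{1/2}$ are multipliers, the denominators are $(1-\psi)^{1/2}$ and $1-\psi$. The bound on $\varphi$ is also best possible, as the constant function $1$ shows.

If the exponent $2$ is retained, then the inclusion of \cite{WP} can be turned into an equality.

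\begin{theorem}\label{B}
Let $\HH$ have a normalized complete Pick kernel.

\textup{(a)} For each nonzero $f\in\HH$ there is a Herglotz function $F\in\HH$ such that $\|F\|\le\sqrt2\|f\|$, $|f|\le\re F$, and $f/F$ is a contractive multiplier. For the Hardy space the constant $\sqrt2$ is best possible.

\textup{(b)} Each nonzero $h\in\WP$ equals $\varphi F^2$ for a contractive multiplier $\varphi$ and a Herglotz function $F\in\HH$ with $\|F\|^2\le2\|h\|_{\WP}$. Consequently,
\[
\WP=\Bigl\{\frac{\varphi}{(1-\psi)^2}:\ \varphi\in\Mult(\HH),\ \psi\in\mathcal S_0,\ \frac1{1-\psi}\in\HH\Bigr\}.
\]
\end{theorem}

For the Hardy space these two theorems are classical. One takes Herglotz integrals of $|f|^2$, $|h|$ and $|f|$.

\medskip

It is remarked in \cite{WP} that no simple description of the weak product is known for the Dirichlet or the Drury--Arveson space. We obtain one by first determining the dual space. For $a\in\mathbb R$ let $\HH_a$ be the space on the unit ball $\Bd\subseteq\mathbb C^d$, $d<\infty$, with kernel $\sum_{j\ge0}(j+1)^{a-1}\la z,w\ra^j$. Up to equivalence of norms this is the Besov space $B^s_{\mathbf 1}$ of \cite{WP} with $a=d+1-2s$. The values $a=0,1,d$ give the Dirichlet, Drury--Arveson and Hardy spaces, and $a>d$ gives weighted Bergman spaces. The kernel is a complete Pick kernel for $a\le1$. For $a<0$ the space is an algebra and equals its own weak product, so we assume $a\ge0$.

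For $b\in\Hol(\Bd)$ set
\[
\|b\|_{\Han}=\sup\{|\la fg,b\ra_{\HH_a}|:\ f,g\text{ polynomials of norm at most }1\}.
\]
The dual of $\HH_a\odot\HH_a$ is the space of all $b$ with $\|b\|_{\Han}<\infty$, see \cite[Section 2.2]{WP}. Let $R$ be the radial derivative, and put $d\omega_n=(1-|z|^2)^{2n+a-d-1}dV$.

\begin{theorem}\label{C}
Let $a\ge0$, and let $n\ge1$ be an integer with $2n+a>d$. Then $\|b\|_{\Han}<\infty$ if and only if $|R^nb|^2d\omega_n$ is a Carleson measure for $\HH_a$. More precisely,
\[
\|b\|_{\Han}^2\approx|b(0)|^2+\sup_{\|f\|_{\HH_a}\le1}\int_{\Bd}|f|^2|R^nb|^2\,d\omega_n,
\]
with constants that depend only on $a,d,n$.
\end{theorem}

For $a\ge d$ this goes back to Nehari, Fefferman, and Coifman, Rochberg and Weiss \cite{CRW}. The case $d=1$, $a=0$ is the theorem of Arcozzi, Rochberg, Sawyer and Wick \cite{ARSW}, see also \cite{CO}. Its real-variable counterpart is due to Maz'ya and Verbitsky \cite{MV}. Cascante and F\`abrega \cite{CF} treated forms on the disc in which one of the two spaces has negative smoothness. For the Drury--Arveson space, Richter and Sunkes \cite{RS} proved that the Carleson condition is sufficient. To our knowledge, necessity was not known for that space when $d\ge2$. The proofs in \cite{ARSW,MV} rely on capacities. Ours does not, and so it also covers the range $1<a<d$, where the real part of the kernel changes sign.

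Theorems \ref{B} and \ref{C} together give the desired description.

\begin{corollary}\label{D}
Let $0\le a\le1$, $\HH=\HH_a$, and let $n$ be as in Theorem \ref{C}. For $h\in\Hol(\Bd)$ the following are equivalent:
\begin{enumerate}
\item[(i)] $h\in\WP$;
\item[(ii)] $Rh=fRg$ for some $f,g\in\HH$;
\item[(iii)] $\int_{\Bd}|R^nh/F|^2d\omega_n<\infty$ for some $F\in\HH$ with $\re F>0$.
\end{enumerate}
\end{corollary}

Theorems \ref{A} and \ref{B} hold in particular for the Drury--Arveson space in infinitely many variables. We do not obtain a version of Theorem \ref{C} for that space, or for nonstandard weights.

Section 2 contains inequalities for Sarason functions and for accretive matrices. In Section 3 we use them to prove Theorems \ref{A} and \ref{B}. Section 4 contains the proofs of Theorem \ref{C} and Corollary \ref{D}, and only its last subsection depends on the earlier sections.

\section{Background on Sarason functions and accretive matrices}

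\subsection{The Sarason function}
Suppose in this subsection that $X$ is finite and that $k$ is a normalized complete Pick kernel. We may take $u=(u_1,\dots,u_e)$ with $e<\infty$. Then $\HH$ is the algebra of all functions that factor through $u$, so each element of $\HH$ is a multiplier. For $\xi,\eta\in\HH^r$ we write $M_\xi^*\eta=\sum_iM_{\xi_i}^*\eta_i$.

The Sarason function of $f\in\HH$ is $V_f=2M_f^*f-\|f\|^2$, see \cite{Factors}. It satisfies $V_f(z_0)=\|f\|^2$. The idea of studying it in the Fock space comes from \cite{JM,Outer}.

\begin{lemma}\label{fock}
For $\xi,\eta\in\HH^r$ we have
\[
\max\Bigl(\|M_\xi^*\eta\|^2,\ \sum_{i,j}\|\xi_i\eta_j\|^2\Bigr)\le2\re\la M_\xi^*\xi,M_\eta^*\eta\ra-\|\xi\|^2\|\eta\|^2 .
\]
In particular, for $f\in\HH$,
\begin{equation}\label{sarason}
M_f^*M_f\le\re M_{V_f},\qquad M_fM_f^*\le\re M_{V_f}.
\end{equation}
\end{lemma}

The first inequality in \eqref{sarason} is a form of the factorization theorem of \cite{Factors}, and the second can be deduced from it and \cite{Hartz}. We will need the vector version, and we prove it directly.

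\begin{proof}
For a word $\alpha$ in the letters $1,\dots,e$ let $u^\alpha$ be the corresponding product, and put $\hat f(\alpha)=\la f,u^\alpha\ra$. Since $k_w(z)=\sum_\alpha u^\alpha(z)\overline{u^\alpha(w)}$, the map $f\mapsto\hat f$ is an isometry into $\ell^2$ and $f=\sum\hat f(\alpha)u^\alpha$. Each $f$ is a finite combination of kernel functions. Hence the $\ell^2$-norm of $\hat f$ on the words of length $n$ decays geometrically in $n$, and the sums below converge absolutely. Because $u^{\alpha\gamma}=u^{\gamma\alpha}$,
\[
\widehat{M_f^*g}(\gamma)=\sum_\alpha\overline{\hat f(\alpha)}\hat g(\alpha\gamma)=\sum_\alpha\overline{\hat f(\alpha)}\hat g(\gamma\alpha).
\]
Define $(f*g)(\gamma)=\sum_{\alpha\beta=\gamma}\hat f(\alpha)\hat g(\beta)$. Then $fg=\sum(f*g)(\gamma)u^\gamma$, so $\|fg\|\le\|f*g\|_{\ell^2}$.

If $\alpha\beta=\alpha'\beta'$, then there is a word $\gamma$ such that either $\alpha=\alpha'\gamma$ and $\beta'=\gamma\beta$, or $\alpha'=\alpha\gamma$ and $\beta=\gamma\beta'$. The two cases overlap only when $\gamma$ is empty. Therefore
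\begin{multline*}
\la f_1*g_1,f_2*g_2\ra=\la M_{f_2}^*f_1,M_{g_1}^*g_2\ra+\la M_{g_2}^*g_1,M_{f_1}^*f_2\ra\\-\la f_1,f_2\ra\la g_1,g_2\ra .
\end{multline*}
Write $\xi*\eta=(\xi_i*\eta_j)_{i,j}$. Summing over $i$ and $j$ gives
\begin{align*}
\|\xi*\eta\|^2=\|\eta*\xi\|^2&=2\re\la M_\xi^*\xi,M_\eta^*\eta\ra-\|\xi\|^2\|\eta\|^2,\\
\la\eta*\xi,\xi*\eta\ra&=\|M_\xi^*\eta\|^2+\|M_\eta^*\xi\|^2-|\la\xi,\eta\ra|^2 .
\end{align*}
We have $|\la\xi,\eta\ra|=|\la M_\eta^*\xi,1\ra|\le\|M_\eta^*\xi\|$. Thus the Cauchy--Schwarz inequality yields $\|M_\xi^*\eta\|^2\le\|\xi*\eta\|^2$, and the first assertion follows. For $r=1$, $\xi=f$ and $\eta=g$, its right hand side equals $\re\la V_fg,g\ra$.
\end{proof}

\subsection{Division by an accretive matrix}

\begin{lemma}\label{matrix}
Let $A$ and $T$ be commuting matrices, and suppose that $P=\re A$ is positive definite.

\textup{(a)} If $|\la Tx,y\ra|^2\le\la Px,x\ra\la Py,y\ra$ for all $x,y$, then $\|TA^{-1}\|\le1$.

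\textup{(b)} If $T^*T\le P$ and $TT^*\le P$, then $\|TA^{-1/2}\|\le1$.
\end{lemma}

\begin{proof}
(a) Differentiating $\|e^{-tA}x\|^2$ shows that
\[
2\int_0^\infty\la Pe^{-tA}x,e^{-tA}x\ra\,dt=\|x\|^2,
\]
and the same holds for $A^*$. Now apply the hypothesis and the Cauchy--Schwarz inequality to
\[
\la TA^{-1}x,y\ra=2\int_0^\infty\la Te^{-tA}x,e^{-tA^*}y\ra\,dt .
\]

(b) Let $W=A^{1/2}$, $S=TW^{-1}$ and $\mathcal L(Y)=W^*Y+YW$. The spectrum of $W$ lies in the right half plane, so $\mathcal L^{-1}(Y)=\int_0^\infty e^{-tW^*}Ye^{-tW}dt$ preserves positivity. Hence it is enough to show that
\[
\mathcal L^2(I-S^*S)=2(P-T^*T)+2\bigl(W^*W-\re(S^*SA)\bigr)
\]
is positive. The first summand is positive by hypothesis. For the second, fix $x$ and put $y=Sx$. Then $Ay=SAx=TWx$, so
\[
\re\la S^*SAx,x\ra=\la Py,y\ra=\re\la Wx,T^*y\ra\le\|Wx\|\la Py,y\ra^{1/2}.
\]
Thus $\re\la S^*SAx,x\ra\le\|Wx\|^2$.
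\end{proof}

\section{Smirnov representations in complete Pick spaces}

\subsection{The optimal denominators}
If $\psi\in\mathcal S_0$, then the Pick matrix at the points $z_0,z$ gives
\begin{equation}\label{schwarz}
|\psi(z)|^2\le1-1/k_z(z).
\end{equation}

We will reduce our statements to finite sets as follows. For a finite set $Y\subseteq X$ that contains $z_0$, the space $\HH|_Y$ has a normalized complete Pick kernel, and restriction to $Y$ does not increase norms. Given contractive multipliers $\varphi_Y,\psi_Y$ of these spaces with $\psi_Y(z_0)=0$, Tychonoff's theorem provides pointwise limits $\varphi,\psi$ along a subnet. Bounds on multiplier norms and on norms in $\HH$ are equivalent to the positivity of finite matrices, so they pass to the limit. By \eqref{schwarz} we also have $1/(1-\psi_Y)\to1/(1-\psi)$ pointwise. An auxiliary parameter may be sent to its limit along the same net.

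\begin{proof}[Proof of Theorem \ref{A}]
By this reduction, applied to $rf$ and $rh$ with $r\uparrow1$, it suffices in (a) and (b) to treat finite $X$ and functions of norm less than $1$. In both cases we construct $V$ such that $V(z_0)=1$ and $P=\re M_V$ is positive definite. Then $\psi=(V-1)/(V+1)\in\mathcal S_0$ and $V=(1+\psi)/(1-\psi)$.

(a) Take $V=V_f+1-\|f\|^2$. By \eqref{sarason} and Lemma \ref{matrix}(b), $f/V^{1/2}$ is a contractive multiplier.

(b) As in \cite[Lemma 3.2]{WP}, the identity $4fg=(f+g)^2+(if-ig)^2$ for $\|f\|=\|g\|$ lets us write $h=\sum f_j^2$ with $s=\sum\|f_j\|^2<1$. Take $V=\sum V_{f_j}+1-s$. By \eqref{sarason},
\[
|\la hx,y\ra|^2\le\sum_j\|f_jx\|^2\sum_j\|M_{f_j}^*y\|^2\le\la Px,x\ra\la Py,y\ra .
\]
By Lemma \ref{matrix}(a), $h/V$ is a contractive multiplier.

(c) From \eqref{schwarz} we get $|1-\psi(z)|\ge1/(2k_z(z))$. If the assertion failed, then every $f\in\HH$ would be $O(k_z(z)^{t/2})$, or every $h\in\WP$ would be $O(k_z(z)^t)$. But evaluation at $z$ has norm $k_z(z)^{1/2}$ on $\HH$ and norm $k_z(z)$ on $\WP$. This contradicts the uniform boundedness principle.
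\end{proof}

\subsection{Herglotz majorants}

\begin{proof}[Proof of Theorem \ref{B}]
(a) First let $X$ be finite. We claim that there is an $F$ with $\|F\|\le\sqrt2\|f\|$ such that
\[
\Theta(F)=\begin{pmatrix}\re M_F&M_f^*\\ M_f&\re M_F\end{pmatrix}\ge0 .
\]
If not, then the compact convex set of these matrices can be separated from the positive cone. Thus there is a $Z\ge0$ with $\operatorname{tr}(Z\Theta(F))<0$ whenever $\|F\|\le\sqrt2\|f\|$. Decomposing $Z$ into positive rank one operators, we obtain $\xi,\eta\in\HH^r$ such that for all these $F$
\[
\re\la F,s\ra+2\re\la f,M_\xi^*\eta\ra<0,\qquad\text{where } s=M_\xi^*\xi+M_\eta^*\eta .
\]
Taking the supremum over $F$ gives $\|s\|<\sqrt2\|M_\xi^*\eta\|$. On the other hand, Lemma \ref{fock} shows that
\[
2\|M_\xi^*\eta\|^2\le4\re\la M_\xi^*\xi,M_\eta^*\eta\ra\le\|s\|^2 .
\]
This contradiction proves the claim.

Subtracting $i\operatorname{Im}F(z_0)$ does not change $\Theta(F)$ or increase $\|F\|$, so we may assume that $F(z_0)$ is real. With $P=\re M_F\ge0$ we have $|\la fx,y\ra|^2\le\la Px,x\ra\la Py,y\ra$. The choice $x=y=k_z$ gives $|f|\le\re F$. For $\varepsilon>0$ the function $F+\varepsilon$ is a Herglotz function, and $f/(F+\varepsilon)$ is a contractive multiplier by Lemma \ref{matrix}(a).

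For general $X$ we pass to the limit over finite sets and $\varepsilon\to0$. This gives $f=\varphi F$ with $F=c\frac{1+\psi}{1-\psi}$, $c\ge0$, and all the required bounds. Since $f\ne0$, we have $c>0$.

Now let $\HH=H^2$, and let $E$ be an arc of normalized length $|E|$. If $v=\re F\ge|f|$, then
\[
\|F\|^2\ge2\int v^2-\Bigl(\int v\Bigr)^2\ge2(1-|E|)\int_E|f|^2,
\]
because $(\int v)^2\le2|E|\int_Ev^2+2\int_{E^c}v^2$. Functions $f$ that concentrate on short arcs show that $\sqrt2$ cannot be lowered.

(b) Apply (a) to the function $f$ in \eqref{square}. For the last assertion, note that $F=c\bigl(\frac2{1-\psi}-1\bigr)$ belongs to $\HH$ if and only if $1/(1-\psi)$ does. The inclusion $\supseteq$ is clear.
\end{proof}

\section{Hankel forms on weighted Besov spaces}

\subsection{Multiplier estimates and sufficiency}
Fix $a\ge0$ and write $\HH=\HH_a$, $\|\cdot\|_c=\|\cdot\|_{\HH_c}$ and $\delta_x=1-|x|^2$. The spaces $\HH_c$ form a complex interpolation scale, and $\|f\|_c\approx|f(0)|+\|Rf\|_{c+2}$. For $c>d$ we have $\|f\|_c^2\approx\int|f|^2\delta^{c-d-1}dV$. For each $n\ge1$ the Bloch norm is comparable to $|f(0)|+\sup\delta^n|R^nf|$, and it dominates $\sup\delta|f|$. See \cite[Chapters 2 and 3]{Zhu}.

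\begin{lemma}\label{rot}
Let $\Lambda$ multiply the homogeneous polynomials of degree $j$ by $\theta_j>0$, where $\theta_j=\theta+O(1/j)$ and $\theta>0$. Then $\Lambda$ and $\Lambda^{-1}$ are bounded for $\|\cdot\|_{\Han}$ and for the norms of $\Mult(\HH_c,\HH_{c'})$. Fej\'er means are contractive for these norms.
\end{lemma}

\begin{proof}
These norms are invariant under the rotations $b\mapsto b(e^{it}\cdot)$. Each of the operators is an integral of rotations against a finite measure. For $\Lambda$ this measure is a point mass plus an $L^2$ density, since $(\theta_j-\theta)\in\ell^2$, and likewise for $\Lambda^{-1}$.
\end{proof}

Thus replacing the inner product of $\HH$ by $\la f,\Lambda g\ra$ changes $\|\cdot\|_{\Han}$ only to an equivalent norm.

Put $M_n(b)=|b(0)|+\|R^nb\|_{\Mult(\HH_a,\HH_{a+2n})}$. Theorem \ref{C} says that $\|b\|_{\Han}\approx M_n(b)$. The next lemma is of a known type, compare \cite[Lemma 4.1]{WP}.

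\begin{lemma}\label{indep}
The norms $M_n$, $n\ge1$, are equivalent. For each integer $s\ge0$ they dominate the norm of $R^jb$ in $\Mult(\HH_{a+2s},\HH_{a+2s+2j})$, $j\ge1$.
\end{lemma}

\begin{proof}
Suppose $M_n(b)\le1$, and let $(j,s)$ stand for the asserted bound. Testing with kernels gives $\delta^n|R^nb|\ls1$. So $b$ is a Bloch function, and $(j,s)$ holds for all $j$ when $a+2s>d$. By interpolation, $(n,s)$ holds for all $s$. The identity
\[
R(fR^jb)=fR^{j+1}b+(Rf)R^jb
\]
shows that, given $(j,s+1)$, the statements $(j,s)$ and $(j+1,s)$ are equivalent. Upward induction on $j$ covers $j>n$. Downward induction on $j$, and for each $j$ on $s$, covers $j<n$.
\end{proof}

We may therefore work with a derivative of very high order. Fix an even integer $K\ge a+d+2$ and set
\[
L=3K,\qquad N=10L,\qquad m=N+a,\qquad q(t)=\prod_{i=0}^{N-1}(t+m+i).
\]
Then $q(R)(1-\la z,y\ra)^{-m}=q(0)(1-\la z,y\ra)^{-m-N}$. Let $d\lambda=c\,\delta^{-d-1}dV$ be the M\"obius invariant measure, and let $d\tau=\delta^ad\lambda$. We choose $c$ so that $q(0)(1-\la z,y\ra)^{-m-N}$ is the Bergman kernel of $\delta^{2N}d\tau$. By Lemma \ref{rot} we may use the inner product
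\[
\la f,g\ra=\int Df\,\overline{Dg}\,d\tau,\qquad Df=\delta^Nq(R)f,
\]
on $\HH$. Its kernel satisfies $q(R)k_z=(1-\la\cdot,z\ra)^{-m}$. Hence the adjoint $J:L^2(\tau)\to\HH$ of the isometry $D$ is given by
\[
J\gamma(z)=\int e_y(z)\gamma(y)\,d\lambda(y),\qquad e_y(z)=\Bigl(\frac{\delta_y}{1-\la z,y\ra}\Bigr)^m,
\]
and $P=DJ$ is an orthogonal projection on $L^2(\tau)$.

The polynomial $q(s+t)-q(s)-q(t)+q(0)$ is divisible by $st$. So the Leibniz rule reads
\begin{equation}\label{leibniz}
D(fg)=fDg+gDf+\sum c_{ij}\,(\delta^lR^jf)(\delta^{N-l}R^ig),
\end{equation}
where the sum is finite and in each term $1\le l\le N-1$, $0\le j\le l$ and $0\le i\le N-l$. We also have
\begin{equation}\label{high}
\|\delta^lR^jf\|_{L^2(\tau)}\ls\|f\|\qquad\text{if } j\le l\text{ and }l\ge N/2 .
\end{equation}

Given $b$, put
\[
\beta=Db,\qquad d\mu=|\beta|^2d\tau .
\]
Since $q(R)b=\Lambda(R^Nb+b(0))$ with $\Lambda$ as in Lemma \ref{rot}, the norm of the embedding $\HH\to L^2(\mu)$ is comparable to $M_N(b)$.

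\begin{proof}[Proof of sufficiency in Theorem \ref{C}]
Let $M_N(b)\le1$, and let $f,g$ be polynomials. Integrate \eqref{leibniz} against $\overline\beta\,d\tau$. The first two terms are $O(\|f\|\|g\|)$ by the Carleson condition. In the others we may assume by symmetry that $l\ge N/2$. Then we use \eqref{high} and
\[
\|\delta^{N-l}(R^ig)\beta\|_{L^2(\tau)}\approx\|(R^ig)\,q(R)b\|_{a+2(N-l)+2N}\ls\|R^ig\|_{a+2(N-l)}\ls\|g\|,
\]
which holds by Lemmas \ref{rot} and \ref{indep}.
\end{proof}

\subsection{Kernel estimates}
We use the notation
\begin{gather*}
\rho(x,y)=|1-\la x,y\ra|,\qquad p(x,y)=\frac{\delta_x}{\rho(x,y)},\\
\Gamma(x,y)=p(x,y)p(y,x),\qquad\kappa(s,t)=\min(s/t,t/s).
\end{gather*}
Note that $p\le2$ and $\Gamma(x,y)\le\min(1,4\kappa(\delta_x,\delta_y))$, and that $(1-\Gamma)^{1/2}$ is the pseudohyperbolic distance. Also $|e_x|=p(x,\cdot)^m$, and the kernel of $P$ with respect to $\lambda$ is $O(\Gamma^N)$.

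\begin{lemma}\label{geo}
\textup{(a)} If $A=1-\la z,x\ra$, $B=1-\la y,z\ra$ and $C=1-\la y,x\ra$, then $|A+B-C|\le2|AB|^{1/2}$. Consequently,
\[
\rho(x,y)\le2\rho(x,z)+2\rho(z,y),\qquad p(x,y)p(y,z)\le8p(x,z).
\]

\textup{(b)} For each $s>0$, the integral $\int\kappa(\delta_x,t)^sp(x,z)^{d+1}d\lambda(x)$ is bounded uniformly in $t>0$ and $z\in\Bd$.

\textup{(c)} If $\chi=e_w$, or $\chi=p(w,\cdot)^s$ for a fixed $s>0$, then
\[
|\chi(z)-\chi(x)|\ls(\rho(x,z)/\delta_w)^{1/2}(|\chi(x)|+|\chi(z)|).
\]

\textup{(d)} The operator $\gamma\mapsto\int\Gamma(\cdot,y)^K\gamma(y)d\lambda(y)$ is bounded on $L^2(\tau)$.
\end{lemma}

\begin{proof}
(a) We have $A+B-C=\delta_z+\la z-y,z-x\ra$. Apply the Cauchy--Schwarz inequality together with $\delta_z+|z-x|^2\le2\re A$ and $\delta_z+|z-y|^2\le2\re B$. The last inequality in (a) follows from the one before it and $\rho(x,y),\rho(y,z)\ge\delta_y/2$.

(b) By \cite[1.4.10]{Rudin}, the mean of $\rho(\cdot,z)^{-d-1}$ over the sphere of radius $r$ is $O(1/(1-r))$. Now integrate in $r$.

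(c) This is trivial unless $\rho(x,z)\le\delta_w/100$. In that case (a) gives
\[
\Bigl|\frac{1-\la z,w\ra}{1-\la x,w\ra}-1\Bigr|\le3\Bigl(\frac{2\rho(x,z)}{\delta_w}\Bigr)^{1/2}<\frac12 .
\]

(d) The unitarily equivalent operator on $L^2(\lambda)$ has kernel
\[
(\delta_x/\delta_y)^{a/2}\Gamma(x,y)^K\ls\Gamma(x,y)^{d+2}.
\]
By (b), Schur's test applies.
\end{proof}

The next lemma replaces the identity $2\re\int\overline g\,dg=|g|^2$ for paths that start at $0$. The symmetrization in its proof is in the spirit of Melnikov and Verdera \cite{MeV}.

\begin{lemma}\label{sym}
Let $\gamma=O(\delta^N)$ be measurable, let $g=J\gamma$, and put $I(z)=\int e_x(z)\gamma(x)\overline{g(x)}\,d\lambda(x)$. Then
\[
\bigl|2\re I(z)-|g(z)|^2\bigr|\ls\int p(x,z)^K|\gamma(x)|^2d\lambda(x).
\]
\end{lemma}

\begin{proof}
Since $\gamma\in L^1(\lambda)$, Fubini's theorem shows that $2\re I(z)-|g(z)|^2$ equals $\iint Q(x,y)\gamma(x)\overline{\gamma(y)}\,d\lambda(x)d\lambda(y)$. In the notation of Lemma \ref{geo}(a),
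\[
Q(x,y)=\delta_x^m\delta_y^m\bigl(A^{-m}C^{-m}+B^{-m}C^{-m}-A^{-m}B^{-m}\bigr).
\]
Put $\pi=p(x,z)p(y,z)$. We claim that $|Q|\ls\pi^K\kappa(\delta_x,\delta_y)^{1/2}$. Since $Q$ is Hermitian, we may assume $|A|\le|B|$.

If $|A|\le|B|/100$, then $|C-B|\le3|AB|^{1/2}\le0.3|B|$. Hence we have $|C^{-m}-B^{-m}|\ls|B|^{-m}|A/B|^{1/2}$, and so $|Q|\ls\pi^m|A/B|^{1/2}$. Moreover,
\[
|A/B|=\kappa\Bigl(\frac{\delta_x}{p(x,z)},\frac{\delta_y}{p(y,z)}\Bigr)\le\frac{4\kappa(\delta_x,\delta_y)}\pi .
\]
If $|A|>|B|/100$, then $|C|\ls|A|\approx|B|$, and $|Q|\ls(\pi\,\Gamma(x,y))^{m/2}$. This proves the claim.

Now use $2|\gamma(x)\gamma(y)|\le|\gamma(x)|^2+|\gamma(y)|^2$ and Lemma \ref{geo}(b).
\end{proof}

\subsection{A local energy estimate}
We turn to necessity. By Lemma \ref{rot} and Fatou's lemma, it suffices to bound the embedding $\HH\to L^2(\mu)$ when $b$ is a polynomial with $\|b\|_{\Han}=1$. We assume this until the end of Section 4.4. Implied constants will not depend on $b$.

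Since $b$ is a polynomial, $\la fg,b\ra$ is defined for all $f,g\in\HH$, and $|\la fg,b\ra|\le\|f\|\|g\|$. Also $\beta=O(\delta^N)$, so the embedding is bounded a priori. Its adjoint $U:L^2(\mu)\to\HH$ satisfies
\begin{equation}\label{DU}
DUv(x)=\delta_x^{-a}\int\overline{e_x}\,v\,d\mu .
\end{equation}

\begin{lemma}\label{growth}
For all $w\in\Bd$ we have $|\beta(w)|\ls1$ and $\int p(w,z)^Kd\mu(z)\ls\delta_w^a$.
\end{lemma}

\begin{proof}
A power series computation shows that
\[
\|(\delta_w/(1-\la\cdot,w\ra))^s\|^2\ls\delta_w^a\qquad\text{if }2s>a .
\]
Now $\la b,e_w\ra=\delta_w^a\beta(w)$, and $e_w$ is the square of such a function. This gives the first estimate.

For the second let $M=K/2$, $v=(\delta_w/(1-\la\cdot,w\ra))^M$ and $g=J(|v|^2\beta)$. Then $\la g,b\ra=\int|v|^2d\mu$. For $i+j\le N$, with derivatives taken in $z$,
\begin{multline*}
\bigl|R^j(1-\la z,w\ra)^M\bigr|\,\bigl|R^i(1-\la z,y\ra)^{-m}\bigr|\ls\rho(z,w)^{\max(M-j,0)}\rho(z,y)^{j-m-N}\\
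\ls\frac{(\rho(z,w)+\rho(z,y))^M}{\rho(z,y)^{m+N}}\ls\frac{\rho(y,w)^M}{p(y,z)^M\rho(z,y)^{m+N}} .
\end{multline*}
The last step uses Lemma \ref{geo}(a). It follows that
\[
|D(g/v)(z)|\ls\int\Gamma(z,y)^{N-M}|v(y)\beta(y)|\,d\lambda(y),
\]
so $\|g/v\|^2\ls\int|v|^2d\mu$ by Lemma \ref{geo}(d). Hence
\[
\int|v|^2d\mu\le\|v\|\|g/v\|\ls\delta_w^{a/2}\Bigl(\int|v|^2d\mu\Bigr)^{1/2}.\qedhere
\]
\end{proof}

Define $d\sigma=|DU1|^2d\tau$. The following lemma is the main step.

\begin{lemma}\label{energy}
For all $w\in\Bd$ we have $\int p(w,x)^{9L}d\sigma(x)\ls\int p(w,z)^{2L}d\mu(z)$.
\end{lemma}

\begin{proof}
Put $\eta=p(w,\cdot)$, $\chi=\eta^{3L}$ and $\mm=\int\eta^{2L}d\mu$. We test the Hankel form on
\[
f=U\chi,\qquad g=J(\chi\beta).
\]
Note that $\|f\|^2=\int f\chi\,d\mu$ and $\|g\|^2\le\int\chi^2d\mu\ls\mm$. Our aim is to show that $\|f\|^2\ls\mm$.

\smallskip
\emph{Step 1: preliminary estimates.} We will often use
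\begin{equation}\label{eta}
\eta(y)p(y,x)\ls\eta(x),\qquad(\delta_x/\delta_w)^{1/2}=\Gamma(x,w)^{1/2}/\eta(x).
\end{equation}
The first relation gives $\eta(y)\ls\eta(x)/\Gamma(x,y)$. With Lemma \ref{geo}(d) applied to $\eta^{r/2}|\beta|$, this yields for $2L\le r\le3L$
\begin{equation}\label{weighted}
\iint(\eta(x)^r+\eta(y)^r)\,\Gamma(x,y)^{5L}|\beta(x)\beta(y)|\,d\lambda(y)d\tau(x)\ls\mm .
\end{equation}

By \eqref{DU} and Lemma \ref{growth} we have $|Df|\ls1$, so $f$ has Bloch norm $O(1)$. Bloch functions are Lipschitz in the Bergman metric, which is at most $\frac12\log(4/\Gamma)$. Therefore
\begin{equation}\label{fbound}
|f(x)-f(w)|\ls\Gamma(x,w)^{-1/2},\qquad\delta^l|R^jf|\ls1\quad(l\ge\max(j,1)).
\end{equation}

For $l\ge\max(i,1)$, differentiation under the integral sign gives the first of the inequalities
\begin{equation}\label{gder}
\delta_x^l|R^ig(x)|\ls\int p(x,y)^lp(y,x)^m\chi(y)|\beta(y)|\,d\lambda(y)\ls\chi(x).
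\end{equation}
The second follows from $|\beta|\ls1$, \eqref{eta} and Lemma \ref{geo}(b).

Next, $p(y,x)p(x,w)\ls p(y,w)$ implies
\[
\eta(y)p(y,x)\ls(\eta(y)p(y,x))^{1/4}\ls\Gamma(y,w)^{1/4}\Gamma(x,w)^{-1/4}.
\]
Using \eqref{eta} and Lemma \ref{geo}(b) again, we obtain
\begin{equation}\label{gbound}
|g(x)|\ls\int\eta(y)^{3L}p(y,x)^md\lambda(y)\ls\eta(x)^{3L-1}\Gamma(x,w)^{-1/4}.
\end{equation}

Finally let $E=Df-\chi DU1$. By \eqref{DU} and Lemma \ref{geo}(c),
\[
|E(x)|\ls\delta_x^{-a}(\delta_x/\delta_w)^{1/2}\int p(x,z)^{m-1}d\mu(z).
\]
We square this and estimate one of the two integrals by Lemma \ref{growth}. With \eqref{eta} and Lemma \ref{geo}(b) we find
\begin{multline}\label{Ebound}
\int|E|^2\Gamma(\cdot,w)^{-1/2}\eta^{2L+2}d\tau\\
\ls\iint\Gamma(x,w)^{1/2}\eta(x)^{2L}p(x,z)^{m-1}d\lambda(x)d\mu(z)\ls\mm .
\end{multline}

\smallskip
\emph{Step 2: the Hankel form.} By \eqref{leibniz} we have $\la fg,b\ra=T_1+T_2+T_3$, where
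\[
T_1=\int f\,Dg\,\overline\beta\,d\tau,\qquad T_2=\int g\,Df\,\overline\beta\,d\tau,
\]
and $T_3$ collects the remaining terms. All integrals converge absolutely by Step 1 and $\beta=O(\delta^N)$.

We have $Dg=P(\chi\beta)$. Since $P\beta=\beta$, the function $P(\chi\beta)-\chi\beta$ is orthogonal to $\beta$. Thus
\[
T_1-\|f\|^2=\int(f-f(w))\bigl(P(\chi\beta)-\chi P\beta\bigr)\overline\beta\,d\tau .
\]
By Lemma \ref{geo}(c), \eqref{eta} and \eqref{fbound},
\[
|f(x)-f(w)|\,|\chi(y)-\chi(x)|\ls\eta(x)^{3L-1}\Gamma(x,y)^{-3L-1}.
\]
The kernel of $P$ is $O(\Gamma^{10L})$, so \eqref{weighted} gives $|T_1-\|f\|^2|\ls\mm$.

For $T_2$ let $I$ be as in Lemma \ref{sym} with $\gamma=\chi\beta$. By \eqref{DU},
\[
T_2=\int\overline I\,d\mu+\int gE\overline\beta\,d\tau .
\]
Lemmas \ref{sym} and \ref{growth} show that
\[
\re\int I\,d\mu\ge\tfrac12\int|g|^2d\mu-C\int|\chi\beta|^2d\tau\ge-C\mm .
\]
The second integral in $T_2$ is $O(\mm)$ by \eqref{gbound}, \eqref{Ebound} and the Cauchy--Schwarz inequality. Hence $\re T_2\ge-C\mm$. It is essential here that $\int|g|^2d\mu$, which we cannot yet estimate, occurs with a positive sign.

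Consider a term $\int(\delta^lR^jf)(\delta^{N-l}R^ig)\overline\beta\,d\tau$ of $T_3$. If $l\ge N/2$, then it is $O(\|f\|\mm^{1/2})$ by \eqref{high} and \eqref{gder}. If $l<N/2$, then $N-l\ge5L$, and the term is $O(\mm)$ by \eqref{fbound}, the first inequality in \eqref{gder}, and \eqref{weighted}.

\smallskip
\emph{Step 3: conclusion.} Since $|\la fg,b\ra|\ls\|f\|\mm^{1/2}$, Step 2 gives
\[
\|f\|^2\ls\|f\|\mm^{1/2}+\mm,
\]
and so $\|f\|^2\ls\mm$. Now $\chi|DU1|\le|Df|+|E|$, and \eqref{Ebound} yields $\int\eta^{8L+2}d\sigma\ls\mm$. This implies the lemma.
\end{proof}

\subsection{The Carleson embedding}
It remains to pass from Lemmas \ref{growth} and \ref{energy} to the boundedness of $U$. This is a $T1$ theorem for a square function. Related testing theorems are due to Arcozzi, Rochberg and Sawyer \cite{ARS}, Volberg and Wick \cite{VW}, and Martikainen and Mourgoglou \cite{MM}. We follow the usual strategy of subtracting local averages, and we give the full proof because our testing condition has tails. Put
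\[
\tilde\mu(x)=\int p(x,z)^Ld\mu(z),\qquad\mathcal Av(x)=\frac1{\tilde\mu(x)}\int p(x,z)^Lv(z)\,d\mu(z).
\]

\begin{lemma}\label{averages}
For all $v\in L^2(\mu)$ we have $\int|\mathcal Av|^2d\sigma\ls\int|v|^2d\mu$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{tails}
\int_{\{\delta_x\le\delta_w\}}p(w,x)^Ld\sigma(x)\ls\tilde\mu(w).
\end{equation}
Apply Lemma \ref{energy} at a point $y$, multiply by $\kappa(\delta_y,\delta_w)p(w,y)^L$, and integrate with respect to $d\lambda(y)$. By Lemma \ref{geo}(a) and (b), the right hand side becomes $O(\tilde\mu(w))$. So it is enough to check that for $\delta_x\le\delta_w$
\[
\int\kappa(\delta_y,\delta_w)p(w,y)^Lp(y,x)^{9L}d\lambda(y)\gtrsim p(w,x)^L .
\]
Let $y_0$ be the point of the segment $[0,x]$ with $|y_0|=|w|$. Then $\rho(y_0,x)\le\delta_w$, so $p(y_0,x)\ge1$ and $p(w,y_0)\gtrsim p(w,x)$. The set $\{y:\Gamma(y,y_0)\ge1/2\}$ has a fixed positive $\lambda$-measure. On it the integrand is comparable to its value at $y_0$, by Lemma \ref{geo}(a). This proves \eqref{tails}.

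The operator $\mathcal A$ is contractive from $L^\infty(\mu)$ to $L^\infty(\sigma)$. By the Marcinkiewicz interpolation theorem, it suffices to prove that $\sigma(S)\ls\int v\,d\mu$ whenever $v\ge0$ and $S$ is a compact subset of the open set $\{\mathcal Av>1\}$.

Let $S_0=S$. As long as $S_{n-1}$ is nonempty, choose $x_n\in S_{n-1}$ with $\delta_{x_n}$ maximal, and set
\[
S_n=\Bigl\{x\in S:\sum_{j\le n}p(x_j,x)^L\le\tfrac12\Bigr\}.
\]
For $i<j$ we have $\delta_{x_j}\le\delta_{x_i}$, so $\Gamma(x_i,x_j)\le p(x_i,x_j)^2\le2^{-2/L}$. Thus the points are uniformly separated in the Bergman metric, and the process stops. If $x\in S_{n-1}\setminus S_n$, then $\delta_x\le\delta_{x_j}$ for all $j\le n$, and $\sum_{j\le n}p(x_j,x)^L>1/2$. By \eqref{tails} and $\mathcal Av(x_j)>1$,
\[
\sigma(S)\ls\sum_j\tilde\mu(x_j)\le\int v(z)\sum_jp(x_j,z)^Ld\mu(z).
\]

It remains to bound the last sum. Fix $z$, and choose $i$ so that $r=\rho(x_i,z)$ is minimal. For $j<i$ we have $\rho(x_j,x_i)\le4\rho(x_j,z)$. Since $x_i\in S_{i-1}$, these terms contribute at most $4^L/2$. For $j\ge i$ we have $\delta_{x_j}\le2r$ and $\rho(x_j,z)\ge r$, so $p(x_j,z)\ls\kappa(\delta_{x_j},r)$. By separation, these terms contribute at most a constant times $\int\kappa(\delta_x,r)p(x,z)^{d+1}d\lambda(x)$. This is bounded by Lemma \ref{geo}(b).
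\end{proof}

\begin{proof}[Proof of necessity in Theorem \ref{C}]
Define
\[
\tilde e_x=e_x-\frac{\int e_x\,d\mu}{\tilde\mu(x)}\,p(x,\cdot)^L .
\]
Then $\int\tilde e_x\,d\mu=0$ and $|\tilde e_x|\ls p(x,\cdot)^L$. By \eqref{DU},
\begin{equation}\label{split}
DUv(x)=\delta_x^{-a}\la v,\tilde e_x\ra_{L^2(\mu)}+\mathcal Av(x)\,DU1(x).
\end{equation}
Lemma \ref{averages} bounds the $L^2(\tau)$-norm of the second term by $C\|v\|_{L^2(\mu)}$.

To treat the first term let $\delta_y\le\delta_x$. By Lemma \ref{geo}(a) and (c),
\[
|\tilde e_x(z)-\tilde e_x(y)|\ls(\delta_y/\delta_x)^{1/2}p(x,z)^Kp(y,z)^{-K-1}.
\]
Since $\tilde e_y$ has mean zero and $L=3K$, it follows that
\[
|\la\tilde e_x,\tilde e_y\ra_{L^2(\mu)}|\ls\kappa(\delta_x,\delta_y)^{1/2}\int p(x,z)^Kp(y,z)^Kd\mu(z).
\]
By symmetry this holds for all $x,y$. Lemmas \ref{geo}(b) and \ref{growth} now give $\int|\la\tilde e_x,\tilde e_y\ra|\,d\lambda(y)\ls\delta_x^a$. So for compactly supported $\gamma\in L^2(\tau)$,
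\[
\Bigl\|\int\gamma(x)\tilde e_x\,d\lambda(x)\Bigr\|^2_{L^2(\mu)}\le\iint|\gamma(x)|^2|\la\tilde e_x,\tilde e_y\ra|\,d\lambda(y)d\lambda(x)\ls\|\gamma\|^2_{L^2(\tau)} .
\]
By duality, the first term in \eqref{split} also has $L^2(\tau)$-norm at most $C\|v\|_{L^2(\mu)}$. Thus $\|U\|\ls1$, which means that $M_N(b)\ls1$. Lemma \ref{indep} completes the proof.
\end{proof}

\subsection{A description of the weak product}

\begin{proof}[Proof of Corollary \ref{D}]
We use the original inner product of $\HH$, whose kernel is a normalized complete Pick kernel. Every multiplier of $\HH$ is bounded, so by interpolation it multiplies $\HH_c$ for all $c\ge a$.

Let $F$ be a Herglotz function. The functions $F^{\pm i}$ are bounded analytic functions of some $\psi\in\mathcal S_0$, so they are multipliers of $\HH$ by von Neumann's inequality. Hence the operator
\[
R_Fv=Rv+\frac{RF}Fv=(1+i)Rv-iF^{-i}R(F^iv)
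\]
maps $\HH_c$ into $\HH_{c+2}$ for all $c\ge a$. It satisfies $R(Fv)=FR_Fv$.

(i)$\Rightarrow$(ii). By Theorem \ref{B}(b) we have $h=Fv$ with $F,v\in\HH$ and $F$ a Herglotz function. The function $R_Fv\in\HH_{a+2}$ vanishes at $0$, so it equals $Rg$ for some $g\in\HH$. Thus $Rh=FRg$.

(ii)$\Rightarrow$(iii). By Theorem \ref{B}(a) we have $f=\varphi F$ with a multiplier $\varphi$ and a Herglotz function $F\in\HH$. Then
\[
R^nh/F=R_F^{n-1}(\varphi Rg)\in\HH_{a+2n}\subseteq L^2(\omega_n).
\]

(iii)$\Rightarrow$(i). The pairing $[f,g]=f(0)\overline{g(0)}+\int R^nf\,\overline{R^ng}\,d\omega_n$ is an inner product on $\HH$ of the kind covered by Lemma \ref{rot}. Let $\ell$ be a functional of norm one on $\WP$. On $\HH$ it is given by $[\cdot,b]$ with $\|b\|_{\Han}\ls1$. Let $h_j$ and $b_j$ be the Fej\'er means of $h$ and $b$. Since $R^nh=F\cdot(R^nh/F)\in L^1(\omega_n)$, we have $\ell(h_j)=[h,b_j]$. By Theorem \ref{C} and Lemma \ref{rot},
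\begin{align*}
|\ell(h_j)|&\le|h(0)b(0)|+\|R^nh/F\|_{L^2(\omega_n)}\|FR^nb_j\|_{L^2(\omega_n)}\\
&\ls|h(0)|+\|F\|\,\|R^nh/F\|_{L^2(\omega_n)} .
\end{align*}
So $(h_j)$ is bounded in $\WP$, and it converges pointwise to $h$. By \cite[Corollary 2.2]{WP}, pointwise limits of bounded sequences in $\WP$ belong to $\WP$.
\end{proof}

\end{document}
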